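# Statistical and Computational Limits of Two-Step Inference with Many Included Covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many covariates can enter a linear first step before root-$n$ inference on a second-step parameter becomes impossible. The answer depends on whether computing time is restricted. For sub-Gaussian covariates of unknown distribution and a twice differentiable moment function, we construct an asymptotically normal estimator that has the textbook variance and allows $n^{2/3}$ covariates. No estimator allows a larger exponent. Under a hardness assumption from lattice cryptography, however, no polynomial-time procedure allows $n^{1/2+\epsilon}$ covariates, even when they are Gaussian. The familiar square-root barrier is therefore computational. With $s$ derivatives, the two exponents are $s/(s+1)$ and $(s-1)/s$. We obtain the exact minimax rate, including logarithmic factors, and we also cover moment functions with kinks. For the gain from optimal treatment targeting, the exponents are $3/5$ and $1/2$.

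## 1 Introduction

Many empirical procedures fit a regression and then use the fitted values in a nonlinear moment condition. Propensity score weighting, control functions and marginal treatment effects all have this form. When the regression has many covariates, noise in the fitted values biases the second step. Cattaneo, Jansson and Ma (2019, CJM hereafter) showed that this bias matters to first order once the number of covariates $k$ is comparable to $\sqrt n$. For moment functions with slightly more than two derivatives, they also showed that the jackknife removes it when $k=O(\sqrt n)$. Later bias corrections allow more covariates but require more derivatives. This leaves open whether the square-root restriction is necessary.

We show that it is not statistically necessary. With sub-Gaussian covariates and two derivatives, conventional Gaussian inference is possible for $k$ as large as $n^{2/3}$. The first step then converges only at rate $n^{-1/6}$. The covariate distribution is unknown, the errors may be heteroskedastic, and no sparsity is assumed. Our estimator averages the rough part of the moment function over a fitted sub-Gaussian population instead of over the sample. Bias corrections that explode under the empirical distribution remain stable under such a population. A matching lower bound shows that the resulting rate is exactly minimax.

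We also show that the square-root restriction is computationally necessary. A polynomial-time estimator that is root-$n$ consistent with $n^{1/2+\epsilon}$ covariates would solve the continuous learning with errors problem. It would therefore yield efficient quantum algorithms for worst-case lattice problems that are believed to be intractable. This conclusion covers any jackknife, bootstrap, orthogonalization or machine learning method that runs in polynomial time. Among such methods, the exponent in CJM is optimal for their class of moment functions.

Section 2 gives the setup and summarizes the results. Section 3 constructs the estimators and develops their distribution theory. Sections 4 and 5 give the statistical and computational lower bounds. Section 6 discusses two examples, and Section 7 concludes. All proofs are in the Appendix.

### 1.1 Related Literature

*Two-Step Estimation with Many Covariates.* Standard theory, including debiased machine learning, typically asks for a first step that converges faster than $n^{-1/4}$ (Newey and McFadden, 1994; Chernozhukov et al., 2018). CJM treat the boundary case. Lin et al. (2024) extend the jackknife to dimension nearly $n^{2/3}$ for estimating equations with three derivatives. Robins et al. (2008) and Bonhomme et al. (2026) construct corrections of higher order. We reach $n^{2/3}$ with two derivatives and $n^{3/4}$ with three.

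*Smooth Functionals.* The closest general results concern $s$-smooth functionals of a $k$-dimensional parameter. Over that class the optimal rate is $n^{-1/2}+(k/n)^{s/2}$, and the critical dimension is $n^{(s-1)/s}$. See Ibragimov, Nemirovskii and Khasminskii (1987), Koltchinskii and Zhilova (2021), Zhou, Li and Zhang (2021), Koltchinskii and Li (2023), and Chang and Kuchibhotla (2026). We find that two-step functionals with sub-Gaussian covariates are easier by a factor of about $\sqrt{k/n}$. The known exponent reappears as the polynomial-time limit.

We borrow the unbiased estimation of Taylor polynomials from this literature. Gaining a logarithm by first approximating a rough function is due to Lepski, Nemirovski and Spokoiny (1999); see also Cai and Low (2011). Our polynomial-time benchmark combines these two ideas.

*Minimum Distance.* Projecting the empirical distribution onto a class of well-behaved laws is a classical device (Yatracos, 1985; Donoho and Liu, 1988), and it is central in robust statistics (Zhu, Jiao and Steinhardt, 2022). We use it to control the variance of a bias correction whose order grows polynomially with $n$.

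*Computational Lower Bounds.* Continuous learning with errors was introduced by Bruna et al. (2021); see also Gupte, Vafa and Vaikuntanathan (2022). Song, Zadik and Bruna (2021) used it to show that periodic functions of a hidden index are hard to learn, and our hard instances build on theirs. In our problem the first step already estimates the index consistently, so the reduction must also simulate first-step data. For this we use a decomposition of Gaussian noise like the one in Brakerski and Döttling (2020). Xie and Huang (2026) study computational barriers to inference in sparse regression. The barrier here arises with an unrestricted least-squares first step and $k$ much smaller than $n$.

## 2 Setup and Overview of Results

We observe i.i.d. copies $w_1,\dots,w_n$ of $w=(y,r,z)$ with law $P$, where $z\in\mathbb R^k$ and

$$r=\mu+\varepsilon,\qquad \mu=z'\beta,\qquad \mathbb E[\varepsilon\mid z]=0 .$$

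The parameter of interest solves $\mathbb E[m(w,\mu,\theta_0)]=0$ for a known function $m$. The main difficulty is to estimate a single moment. We therefore suppress $\theta$ until Theorem 2 and study

$$\tau=\mathbb E[m(w,\mu)] .$$

Throughout, $n^{\delta}\le k\le n^{1-\delta}$ for a fixed $\delta\in(0,1/2)$.

Two indices describe the smoothness of $m$ in $\mu$. The first, $s\ge1$, counts derivatives. The second, $\gamma\in\{0,1\}$, may be taken equal to one when the roughness is confined to a few kinks and the index has a bounded density. We assume $s+\gamma\ge2$. A twice differentiable moment function has $(s,\gamma)=(2,0)$, and $\mu_+=\max\{\mu,0\}$ has $(s,\gamma)=(1,1)$. Define

$$\mathscr R_n=\sqrt{\frac{k\log\log n}{n}}\left(\frac{k}{n\log n}\right)^{s/2+\gamma/4},\qquad \mathscr C_n=\left(\frac{k}{n\log n}\right)^{(s+\gamma)/2}.$$

Our first main result is that the minimax rate for $\tau$ is $n^{-1/2}+\mathscr R_n$ (Theorems 1 and 3). Our second is that the best rate in polynomial time is $n^{-1/2}+\mathscr C_n$ (Theorems 1 and 4). The second statement holds up to a factor $n^{\epsilon}$ under a polynomial hardness assumption, and up to a constant under an exponential one.

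For $k=\lfloor n^\alpha\rfloor$, the largest exponents that permit root-$n$ inference are therefore

$$\alpha_{\rm stat}=1-\frac1{s+1+\gamma/2},\qquad \alpha_{\rm comp}=1-\frac1{s+\gamma}.$$

| Second step | $(s,\gamma)$ | Any estimator | Polynomial time |
|---|---|---|---|
| Two derivatives | $(2,0)$ | $n^{2/3}$ | $n^{1/2}$ |
| $s$ derivatives | $(s,0)$ | $n^{s/(s+1)}$ | $n^{(s-1)/s}$ |
| Kink | $(1,1)$ | $n^{3/5}$ | $n^{1/2}$ |
| Cubic spline | $(3,1)$ | $n^{7/9}$ | $n^{3/4}$ |

When $\gamma=0$, restricting attention to polynomial time costs exactly one derivative.

We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|_{Q,p}$ for the $L^p(Q)$ norm, and $Qg=\int g\,dQ$. The law is omitted when it is clear from context.

## 3 Inference Beyond the Square-Root Barrier

### 3.1 Regularity Conditions

Fix constants $C_0$ and $q\ge0$, and a known compact set $\mathcal B\subset\{b\in\mathbb R^k:|b|\le C_0\}$. Put $L=\lceil s\rceil+1$ and $s_p=s+\gamma/p$. Let $\Delta_hm(w,u)=m(w,u+h)-m(w,u)$, and let $\Delta_h^L$ be its $L$-fold iterate. The symbol $\partial$ denotes differentiation in $u$.

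**Assumption 1 (First Step).**

(i) $\|v'z\|_p\le C_0\sqrt p$ for all unit vectors $v$ and all $p\ge1$.

(ii) $\Sigma=\mathbb E[zz']\succeq I/C_0$, $\beta\in\mathcal B$, and $\mathbb E[\varepsilon^4\mid z]\le C_0$.

**Assumption 2 (Second Step).** There is a known function $A(w)\ge1$ such that the following hold for all $u\in\mathbb R$ and $0<|h|\le1$.

(i) For all $w$,

$$|m(w,u)|+\frac{|\Delta_hm(w,u)|}{|h|}+\frac{|\Delta^L_hm(w,u)|}{|h|^s}\le A(w)(1+|u|)^q .$$

(ii) $\|A\|_{16/\delta}\le C_0$, and for $p\in\{1,2\}$ and $b\in\mathcal B$,

$$\|\Delta_h^Lm(w,z'b+u)\|_p\le C_0(1+|u|)^q|h|^{s_p}.$$

(iii) The derivative $\dot m=\partial m(w,\mu)$ exists almost surely.

Let $\mathcal P$ be the class of laws satisfying the model and both assumptions. Let $\mathcal Q\supset\mathcal P$ be the class of all laws satisfying Assumptions 1(i) and 2(ii). The function $m$ may change with $n$, provided the constants do not.

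The coordinates of $z$ may be dependent or discrete, and they may include an intercept. When $\gamma=0$, the difference bound in Assumption 2(ii) follows from the other conditions after enlarging $C_0$. When $\gamma=1$ and $s$ is an integer, the following conditions suffice for it:

- $m(w,\cdot)$ is $C^{s-1}$ and piecewise $C^{s+1}$, with finitely many fixed knots and derivatives bounded by $A(w)(1+|u|)^q$.
- $\mathbb E[A^2\mid z]$ is bounded.
- The densities of $z'b$, $b\in\mathcal B$, are uniformly bounded.

Indeed, the difference is then of order $|h|^s$ within $L|h|$ of a knot and of order $|h|^{s+1}$ elsewhere.

### 3.2 Construction of the Estimators

*Smoothing.* Let $\kappa$ be an even Schwartz function with integral one whose Fourier transform is supported in $[-1,1]$. For $t\ge1$ define the Jackson approximation

$$m_t(w,u)=\int m(w,u+v/t)K(v)\,dv,\qquad K(v)=\sum_{l=1}^L(-1)^{l+1}\binom Ll\frac{\kappa(v/l)}{l}.$$

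The function $m_t(w,\cdot)$ contains no frequencies above $t$. For a small constant $c_T>0$, set

$$T=\sqrt{\frac{c_Tn\log n}{k}},\qquad \lambda=\min\{(n/k)^{1/4},k^{1/5}\},\qquad U=\lambda T,$$

$$\rho=\sqrt{k/n}\,\log n,\qquad D=\lceil (U\rho)^2\log n\rceil,\qquad B=2D .$$

*Sample splitting.* Take two disjoint subsamples of size $N=B\lfloor(n-n/\log n)/(2B)\rfloor$, with empirical laws $\mathbb P_1$ and $\mathbb P_2$. Let $\bar\beta$ be the least-squares estimate from the remaining observations. Divide the second subsample into $B$ equal blocks, with least-squares estimates $\hat\beta_1,\dots,\hat\beta_B$. Generalized inverses are used where needed.

*Bias correction.* For a law $R$ and a function $g(w,u)$ that is smooth in $u$, let

$$\mathsf U[R,g]=\int\sum_{j=0}^D\frac{\partial^jg(w,z'\bar\beta)}{j!}\binom Bj^{-1}\sum_{\substack{S\subset\{1,\dots,B\}\\|S|=j}}\ \prod_{l\in S}z'(\hat\beta_l-\bar\beta)\,dR(w).$$

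This is a Taylor expansion around $\bar\beta$ in which each power of $z'(\beta-\bar\beta)$ is replaced by an unbiased estimate.

*The fitted population.* Let $m^{\rm hi}=m_U-m_T$. Let $g_b(w)$ be $m^{\rm hi}(w,z'b)$ clipped to $[-M,M]$, where $M=T^{-s}n^{\delta/8}$. Define

$$\operatorname{dist}(Q)=\sup\{|(Q-\mathbb P_1)g_b|:\ b\in\mathcal B,\ |b-\bar\beta|\le\rho\},$$

with an empty supremum read as zero. Choose $\hat Q\in\mathcal Q$ that minimizes this distance to within $1/n$. The choice can be made measurably. The functions $b\mapsto Qg_b$ lie in the separable space $C(\mathcal B)$, so it suffices to search a fixed countable subset of $\mathcal Q$.

*The estimators.* Set

$$\tilde\tau_1=\mathsf U[\mathbb P_1,m_T],\qquad \hat\tau_1=\mathsf U[\mathbb P_1,m_T]+\mathsf U[\hat Q,m^{\rm hi}].$$

Define $\tilde\tau_2$ and $\hat\tau_2$ by exchanging the two subsamples. Finally, let $\tilde\tau=(\tilde\tau_1+\tilde\tau_2)/2$ and $\hat\tau=(\hat\tau_1+\hat\tau_2)/2$.

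The sums over $S$ are elementary symmetric polynomials and can be computed recursively. Hence $\tilde\tau$ takes $O(n^3)$ operations, counting each one-dimensional integral $\partial^jm_T$ as one operation. The estimator $\hat\tau$ also requires the search for $\hat Q$.

For standard errors, let $\hat\Sigma=\mathbb P_1zz'$ and $\hat\Gamma=\mathbb P_1[\partial m_{\log n}(w,z'\bar\beta)z]$. Let $\hat V$ be the variance under $\mathbb P_2$ of

$$m(w,z'\bar\beta)+\hat\Gamma'\hat\Sigma^{-1}z(r-z'\bar\beta).$$

### 3.3 Distribution Theory

When $k$ is fixed, the usual two-step estimator has influence function

$$\psi(w)=m(w,\mu)-\tau+\Gamma'\Sigma^{-1}z\varepsilon,\qquad \Gamma=\mathbb E[\dot mz].$$

Write $V=\mathbb E[\psi^2]$.

**Theorem 1 (Asymptotic Representation).** Suppose Assumptions 1 and 2 hold and $c_T$ is sufficiently small, depending only on $\delta,s,q,C_0$ and $\kappa$. Then, uniformly over $\mathcal P$,

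$$\hat\tau-\tau=\frac1n\sum_{i=1}^n\psi(w_i)+o_{\mathbb P}(n^{-1/2})+O_{\mathbb P}(\mathscr R_n),$$

$$\tilde\tau-\tau=\frac1n\sum_{i=1}^n\psi(w_i)+o_{\mathbb P}(n^{-1/2})+O_{\mathbb P}(\mathscr C_n),$$

and $\hat V-V=o_{\mathbb P}(1)$. If $V$ is bounded away from zero and $\mathscr R_n=o(n^{-1/2})$, then

$$\sqrt{n/\hat V}\,(\hat\tau-\tau)\rightsquigarrow\mathrm N(0,1).$$

The same limit holds for $\tilde\tau$ if $\mathscr C_n=o(n^{-1/2})$.

With two derivatives, the condition for $\hat\tau$ is $k=o\big((n\log n)^{2/3}/(\log\log n)^{1/3}\big)$.

To see the role of $\hat Q$, consider the $j$th term of $\mathsf U[R,m_t]$. Its variance is governed by $(t^2z'\tilde z/n)^j/j!$, where $z$ and $\tilde z$ are independent draws from $R$. Under a sub-Gaussian law, $z'\tilde z$ has order $\sqrt k$. The correction is then stable for $t^2$ up to order $n/\sqrt k$. Under the empirical law, the two draws coincide with probability $1/N$, in which case $z'\tilde z$ has order $k$. This produces a factor $N^{-1}\exp(Ct^2k/n)$ and limits $t$ to order $T$.

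Replacing $\mathbb P_1$ by $\hat Q$ removes this obstruction. The price is a uniform estimation error of relative size about $\sqrt{k/n}$, which is paid only on the small component $m^{\rm hi}$.

We now return to GMM. Let $m(w,u,\theta)$ be vector valued, with $m$ and $\theta$ of fixed dimensions, and put $G(\theta)=\mathbb E[m(w,\mu,\theta)]$.

**Assumption 3 (GMM).**

(i) The parameter space $\Theta$ is fixed, compact and convex, and it contains the ball of radius $1/C_0$ around $\theta_0$. Moreover, $G(\theta_0)=0$ and $|G(\theta)|\ge|\theta-\theta_0|/C_0$ on $\Theta$.

(ii) Each component of $m(\cdot,\cdot,\theta)$ satisfies Assumption 2, with $A$ and the constants common to all $\theta$.

(iii) $|\partial_\theta m(w,u,\theta)|\le A(w)(1+|u|)^q$, and for $|h|\le1$,

$$|\partial_\theta m(w,u+h,\theta')-\partial_\theta m(w,u,\theta)|\le A(w)(1+|u|)^q(|h|+|\theta'-\theta|).$$

(iv) The weighting matrix $\Omega_n$ converges in probability to a fixed positive definite $\Omega_0$.

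Let $\theta^{(0)}$ minimize $|\mathbb P_1m(w,z'\bar\beta,\theta)|$ over a grid of mesh $\rho$ in $\Theta$. Put $\hat M=\mathbb P_1\partial_\theta m(w,z'\bar\beta,\theta^{(0)})$ and $\hat H=(\hat M'\Omega_n\hat M)^{-1}\hat M'\Omega_n$. Given $\theta^{(j)}$, let $\bar\theta^{(j)}$ be the nearest point of $\Theta$ on a grid of mesh $e_j=\max\{\rho^{j+1},n^{-1/2}\}$, and set

$$\theta^{(j+1)}=\bar\theta^{(j)}-\hat H\hat\tau(\bar\theta^{(j)}).$$

Here $\hat\tau(\theta)$ applies our estimator to each component of $m(\cdot,\cdot,\theta)$. Define $\hat\theta=\theta^{(J)}$ with $J=\lceil2/\delta\rceil$.

**Theorem 2 (Two-Step GMM).** Suppose Assumptions 1 and 3 hold, $c_T$ is as in Theorem 1, and $\mathscr R_n=o(n^{-1/2})$. Let $M_0=\partial_\theta G(\theta_0)$, and let $\psi_\theta$ be the influence function for $m(\cdot,\cdot,\theta)$. Then

$$\sqrt n(\hat\theta-\theta_0)=-(M_0'\Omega_0M_0)^{-1}M_0'\Omega_0\frac1{\sqrt n}\sum_{i=1}^n\psi_{\theta_0}(w_i)+o_{\mathbb P}(1).$$

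The variance of the leading term is consistently estimated by $\hat H\hat V\hat H'$, with $\hat V$ evaluated at $\bar\theta^{(J-1)}$. If $\mathscr C_n=o(n^{-1/2})$, the same conclusions hold with $\tilde\tau$ in place of $\hat\tau$.

## 4 The Statistical Limit

For each smoothness level, one fixed moment function gives both lower bounds. Let $y\in\{-1,1\}$ and $m(w,u)=yf(u)$, where

$$f(u)=\begin{cases}\sum_{j\ge1}2^{-js}\cos(2^ju),&\gamma=0,\ s\ge2,\\[2pt] u_+^s,&\gamma=1,\ s\in\{1,2,\dots\}.\end{cases}\tag{1}$$

Let $\mathcal G$ consist of the laws with $z\sim\mathrm N(0,I_k)$, $1\le|\beta|\le2$, and $\varepsilon\sim\mathrm N(0,1)$ independent of $(y,z)$.

In the first case of (1),

$$|\Delta_h^Lf|\le\sum_j2^{-js}\min\{2,2^j|h|\}^L\le C|h|^s.$$

In the second case, $|\Delta_h^Lf(u)|\le C|h|^s\mathbf 1\{|u|\le L|h|\}$. Thus $\mathcal G\subset\mathcal P$ when $\mathcal B=\{1\le|b|\le2\}$, $q=s$, and $C_0$ is large.

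**Theorem 3 (Minimax Lower Bound).** For the moment function in (1), there is $c>0$ such that

$$\liminf_{n\to\infty}\ \inf_{\check\tau}\ \sup_{P\in\mathcal G}\ \mathbb P\big[|\check\tau-\tau|\ge c(n^{-1/2}+\mathscr R_n)\big]\ge\frac13,$$

where the infimum is over all estimators.

Theorems 1 and 3 identify the minimax rate up to a constant. They also show that knowing the covariates and errors to be standard Gaussian would not improve it.

## 5 The Computational Limit

In the *continuous learning with errors* (CLWE) problem in dimension $\ell$, an algorithm receives independent pairs $(x_i^\circ,\phi_i)$ with $x_i^\circ\sim\mathrm N(0,I_\ell)$. It must distinguish two cases:

- *Null:* $\phi_i$ is uniform on $[0,2\pi)$ and independent of $x_i^\circ$.
- *Planted:* $\phi_i=6\sqrt\ell\,v^{\circ\prime}x_i^\circ+e_i \pmod{2\pi}$. Here $v^\circ$ is a single uniformly random unit vector, and the $e_i$ are independent $\mathrm N(0,1)$ errors.

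We say that an algorithm solves CLWE if its acceptance probabilities in the two cases differ by at least $1/4$ for all large $\ell$. As is customary, we describe algorithms over the reals, with real quantities represented to polynomially many digits.

**Assumption 4 (Hardness).**

(i) No randomized algorithm solves CLWE in time polynomial in $\ell$.

(ii) For some $c_0>0$, no randomized algorithm solves CLWE in time $2^{c_0\ell}$.

Bruna et al. (2021) prove the following. Consider CLWE, in their normalization, with noise parameter in $(0,1)$, frequency at least $2\sqrt\ell$, and a polynomially bounded ratio of frequency to noise. A polynomial-time algorithm for this problem yields polynomial-time quantum algorithms that approximate the worst-case lattice problems GapSVP and SIVP within polynomial factors.

Our parameters correspond to frequency $6\sqrt{\ell/(2\pi)}>2\sqrt\ell$ and noise $(2\pi)^{-1/2}$. Part (i) therefore follows from the standard worst-case assumption of lattice cryptography. Part (ii) is stronger, and we use it only to obtain the exact order.

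**Theorem 4 (Polynomial-Time Lower Bound).** Let $k=k_n$ be computable in polynomial time, let $m$ be as in (1), and let $\check\tau$ be any randomized polynomial-time estimator. Under Assumption 4(i), for every $\epsilon>0$,

$$\sup_{P\in\mathcal G}\mathbb P\big[|\check\tau-\tau|\ge n^{-\epsilon}\mathscr C_n\big]>\frac13\qquad\text{for infinitely many }n.$$

Under Assumption 4(ii), $n^{-\epsilon}$ can be replaced by a positive constant that depends on the estimator.

**Remark 1 (The Range in CJM).** For $\gamma=0$ and $2<s<3$, the function $yf(\mu)-\theta$ has a bounded, Hölder continuous second derivative in $\mu$. It satisfies the regularity conditions of CJM on $\mathcal G$. Given $\epsilon>0$, choose $s$ so close to two that $(s-1)/s<1/2+\epsilon$. Under Assumption 4(i), no polynomial-time method is then uniformly root-$n$ consistent with $k=\lfloor n^{1/2+\epsilon}\rfloor$. Yet $\hat\tau$ is uniformly root-$n$ consistent whenever $\epsilon\le1/6$.

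## 6 Examples

### 6.1 Regression on a Generated Regressor

Marginal treatment effect and control function estimators often regress $y$ on a fixed basis $p(\mu)$. The moment function is $p(\mu)(y-p(\mu)'\theta)$. For cubic splines and an index with bounded density, $(s,\gamma)=(3,1)$. Under its remaining conditions, Theorem 2 allows $n^{7/9}$ covariates or instruments, and its polynomial-time version allows $n^{3/4}$.

Neither exponent can be improved for projection coefficients in general. The coefficient in the regression of $y$ on $\mu_+^3$ is $\mathbb E[y\mu_+^3]/\mathbb E[\mu_+^6]$. Its denominator is bounded above and away from zero on $\mathcal G$, so the hypotheses used to prove Theorems 3 and 4 separate it at the same rates as $\tau$. These lower bounds do not assume that the second-step regression is a correctly specified conditional mean.

### 6.2 The Gain from Optimal Targeting

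Consider an experiment with outcome $Y$ and a treatment $W$ assigned with probability $1/2$. If $r=2(2W-1)Y$, then $\mu$ is the conditional average treatment effect. The gain from treating exactly those who benefit, relative to treating nobody, is $\mathbb E[\mu_+]$. This moment function is not differentiable, so it lies outside the theory of CJM.

**Corollary 1 (Optimal Targeting).** Let $m(w,u)=u_+$, $(s,\gamma)=(1,1)$, $q=1$, $\mathcal B=\{1\le|b|\le2\}$ and $k=\lfloor n^\alpha\rfloor$, with $C_0$ large. Uniformly root-$n$ consistent estimation over $\mathcal P$ is possible if and only if $\alpha\le3/5$. Under Assumption 4(i), it is possible in polynomial time if and only if $\alpha\le1/2$.

## 7 Conclusion

Root-$n$ inference in two-step models has separate statistical and computational limits on the number of first-step covariates. For twice differentiable moment functions they are $n^{2/3}$ and $n^{1/2}$. The estimator that attains the first limit is not a practical proposal, and under Assumption 4(i) no polynomial-time substitute exists.

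CJM also asked whether resampling can remove the bias after model selection. Our lower bounds hold even when the relevant covariates are known. At their level of smoothness, and under the same hardness assumption, no polynomial-time combination of selection and resampling can therefore succeed in general once $n^{1/2+\epsilon}$ covariates matter.

Our upper bounds use an exactly linear first step, global smoothness bounds, and sub-Gaussian covariates. The last condition excludes large sets of mutually exclusive dummies and localized series bases, which CJM allow. We make no claim about those designs, or about $k$ proportional to $n$.

## Appendix A: Proofs for Section 3

We argue along an arbitrary sequence of laws in $\mathcal P$, which gives uniformity. The constants $c,C$ may change from line to line but do not depend on $n$, $k$, $j$ or the law. The constants in Lemmas 1–3 also do not depend on $c_T$, once $n$ is large.

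We use two standard consequences of Assumption 1(i); see Vershynin (2012). First, $\||z|\|_p\le C(\sqrt k+\sqrt p)$. Second, the sample second-moment matrix of $n'\ge k$ observations is within $C\sqrt{k/n'}$ of $\Sigma$ in operator norm, with probability at least $1-2e^{-k}$.

Since $D=\lceil c_T\lambda^2\log^4n\rceil$, for large $n$ we have

$$n^\delta\le T^2\le n,\qquad U\le n,\qquad \log^2n\le D\le k,\qquad \frac{U^2\sqrt k}{n}\to0,\qquad \frac{kB}{n}\to0.\tag{2}$$

Also $\mathscr C_n\asymp T^{-s_1}$ and $\mathscr R_n\asymp T^{-s_2}\sqrt{k\log\log n/n}$. Finally,

$$U^{-s_1}=O(\mathscr R_n)+o(n^{-1/2}).\tag{3}$$

To verify (3), recall that $s_1\ge2$. If $\lambda=(n/k)^{1/4}$, then $U^{-s_1}\le\sqrt{k/n}\,T^{-s_2}$. Otherwise $k\le n^{5/9}$, and $U^{-2}\le k^{3/5}/n\le n^{-2/3}$.

### A.1 Smoothing

For $1\le p\le8$ define

$$\|g\|_{(p)}=\sup_{Q\in\mathcal Q,\,b\in\mathcal B,\,u}\frac{\|g(w,z'b+u)\|_{Q,p}}{(1+|u|)^q},\qquad \|g\|_{(\infty)}=\sup_{w,u}\frac{|g(w,u)|}{A(w)(1+|u|)^q}.$$

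Hölder's inequality gives $\|g\|_{(p)}\le C\|g\|_{(\infty)}$. Put $s_\infty=s$, $\eta=\delta/4$ and $p_0=1/(1-\eta)$.

**Lemma 1.** For $1\le t\le t'$:

(a) $\|m-m_t\|_{(p)}\le Ct^{-s_p}$ for $p\in[1,2]\cup\{\infty\}$.

(b) $\|\partial^jm_t\|_{(\infty)}\le C^jt^{j-1}$ for $j\ge1$.

(c) $\|\partial m_{t'}-\partial m_t\|_{(2)}\le Ct^{1-s_2}$, and $\|\partial m_t(w,\mu)-\dot m\|_{P,2}\le Ct^{-1/2}$.

(d) $\|\partial^jm_t\|_{(p_0)}\le C^jt^{j-2+\eta}$ for $j\ge2$.

*Proof.* Interpolation in Assumption 2, together with the growth bound for $|h|>1$, shows that for all $h$

$$\|\Delta_h^Lm\|_{(p)}\le C|h|^{s_p}(1+|h|)^q,\qquad \|\Delta_hm\|_{(\infty)}\le C|h|(1+|h|)^q.$$

Part (a) now follows from Minkowski's inequality and the identity

$$m-m_t=(-1)^L\int\Delta^L_{v/t}m\ \kappa(v)\,dv.$$

Next, suppose $g(w,\cdot)$ is continuous, has polynomial growth, and has spectrum in $[-t,t]$. Then $g=g*t\tilde\kappa(t\,\cdot)$ for a fixed Schwartz function $\tilde\kappa$ whose Fourier transform equals one on $[-2,2]$. Differentiating, and using $1+|u+v|\le(1+|u|)(1+|v|)$, gives Bernstein's inequality

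$$\|\partial g\|_{(p)}\le Ct\|g\|_{(p)}.\tag{4}$$

Since $K$ is even and $\int K'=0$,

$$\partial m_t=t\int\Delta_{-v/t}m\ K'(v)\,dv.\tag{5}$$

This proves (b) for $j=1$. The other cases follow from (4).

If $t\le\tilde t\le2t$, then (a) and (4) give

$$\|\partial^j(m_{\tilde t}-m_t)\|_{(p)}\le Ct^{j-s_p},\qquad j=1,2.$$

Sum this bound over dyadic steps from $t$ to $t'$, with $j=1$ and $p=2$. Since $s_2\ge3/2$, we obtain the first claim in (c). By (5) and dominated convergence, $\partial m_{t'}(w,\mu)\to\dot m$ almost surely as $t'\to\infty$. Fatou's lemma gives the second claim.

Finally, sum from $1$ to $t$ with $j=2$ and $p=p_0$. Since $s_{p_0}\ge2-\eta$, we get $\|\partial^2m_t\|_{(p_0)}\le Ct^\eta$. Applying (4) proves (d). ∎

### A.2 The Bias Correction

Let $F$ be a polynomial on $\mathbb R^k$ of degree at most $D$. For a center $b_0$ define

$$F^\sharp(b_1,\dots,b_B)=\sum_{j=0}^D\frac1{j!}\binom Bj^{-1}\sum_{|S|=j}\nabla^jF(b_0)\Big[\bigotimes_{l\in S}(b_l-b_0)\Big].$$

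**Lemma 2.** The function $F^\sharp$ does not depend on $b_0$. Suppose $b_1,\dots,b_B$ are independent, with mean $\beta$ and covariance matrices at most $(C_1B/n)I$. Then

$$F^\sharp=F(\beta)+\nabla F(\beta)'\frac1B\sum_l(b_l-\beta)+\mathrm{Rem},$$

where

$$\mathbb E[\mathrm{Rem}^2]\le\sum_{j=2}^D\frac{(2C_1/n)^j}{j!}|\nabla^jF(\beta)|^2 .$$

*Proof.* The function $F^\sharp$ is symmetric, is affine in each argument, and satisfies $F^\sharp(b,\dots,b)=F(b)$. These properties determine it. Indeed, the part of degree $j$ of any such function is $\sum_{|S|=j}A_j[\otimes_{l\in S}b_l]$ for a symmetric tensor $A_j$, and the values on the diagonal determine $A_j$.

We may therefore take $b_0=\beta$. Terms with different $S$ are then uncorrelated. The part of order $j$ has second moment at most

$$(j!)^{-2}\binom Bj^{-1}(C_1B/n)^j|\nabla^jF(\beta)|^2.$$

Since $j\le B/2$, we have $\binom Bj\ge(B/2)^j/j!$, which gives the bound. ∎

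Observe that $\mathsf U[R,m_t]=F_{R,t}^\sharp(\hat\beta_1,\dots,\hat\beta_B)$, where

$$F_{R,t}(b)=\sum_{j=0}^D\int\frac{\partial^jm_t(w,z'\bar\beta)}{j!}\{z'(b-\bar\beta)\}^j\,dR.$$

Its derivatives at the true coefficient are

$$\nabla^jF_{R,t}(\beta)=R[g_{t,j}z^{\otimes j}],\qquad g_{t,j}(w)=\sum_{l=0}^{D-j}\frac{\partial^{j+l}m_t(w,z'\bar\beta)}{l!}\{z'(\beta-\bar\beta)\}^l.$$

The next lemma holds for every law in $\mathcal Q$. This is what allows us to apply it to $\hat Q$.

**Lemma 3.** Fix $\beta\in\mathcal B$ and $\bar\beta$ with $|\bar\beta-\beta|\le\rho$. For large $n$, all $Q\in\mathcal Q$ and $t\in\{T,U\}$:

(a) $\|g_{t,j}-\partial^jm_t(w,z'\beta)\|_{Q,4}\le C^{j+1}t^{j-2}/n$ for $0\le j\le D$.

(b) For any fixed $C_1$,

$$\sum_{j=2}^D\frac{(2C_1/n)^j}{j!}\big|Q[g_{t,j}z^{\otimes j}]\big|^2\le Cn^{-1-\delta/2}.$$

*Proof.* (a) Put $l=D+1-j$ and $\bar A=A(w)(1+|z'\beta|+|z'\bar\beta|)^q$, so that $\|\bar A\|_{Q,8}\le C$. By Taylor's theorem and Lemma 1(b), the difference is at most

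$$C^{D+1}t^D\bar A\,|z'(\beta-\bar\beta)|^l/l!.$$

Assumption 1(i) and $l!\ge(l/e)^l$ bound its $L^4$ norm by $C^{j+1}t^{j-1}(x/\sqrt l)^l$, where $x=CU\rho$. Maximizing $(ex/\sqrt l)^l$ over $l>0$ shows that

$$(x/\sqrt l)^l\le\exp(-l+ex^2/2).$$

For large $n$ we have $ex^2\le D$. The right side is then at most $e^{j-D/2}\le e^jn^{-2}$. Since $t\le n$, part (a) follows.

(b) By (a) and Lemma 1(d), $\|g_{t,j}\|_{Q,p_0}\le C^jt^{j-2+\eta}$ for $j\ge2$. Let $w$ and $\tilde w$ be independent draws from $Q$. Conditioning on $\tilde z$, and using $j\le k$, gives

$$\|z'\tilde z\|_{j/\eta}\le C\sqrt j\,\||\tilde z|\|_{j/\eta}\le C\sqrt{jk}.$$

Hölder's inequality on the product space now yields

$$\big|Q[g_{t,j}z^{\otimes j}]\big|^2=\mathbb E\big[g_{t,j}(w)g_{t,j}(\tilde w)(z'\tilde z)^j\big]\le C^jt^{2j-4+2\eta}(jk)^{j/2}.$$

Because $j^{j/2}/j!\le e^j$, the sum in (b) is at most

$$t^{2\eta-4}\sum_{j\ge2}(Ct^2\sqrt k/n)^j.$$

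By (2), this is at most $Ct^{2\eta}k/n^2\le Cn^{-1-\delta/2}$. ∎

### A.3 The Fitted Population

**Lemma 4.** On the event $|\bar\beta-\beta|\le\rho$,

$$(\hat Q-P)\,m^{\rm hi}(w,z'\beta)=O_{\mathbb P}(\mathscr R_n)+o(n^{-1/2}).$$

*Proof.* By Lemma 1(a), $\|m^{\rm hi}\|_{(\infty)}\le CT^{-s}$ and $\|m^{\rm hi}\|_{(2)}\le CT^{-s_2}$. For any $Q\in\mathcal Q$, Markov's inequality with exponent $8/\delta$ gives

$$Q(|m^{\rm hi}(w,z'\beta)|>M)\le C/n.$$

By the Cauchy–Schwarz inequality, clipping changes the mean under $Q$ by at most $CT^{-s_2}n^{-1/2}$. Since $P\in\mathcal Q$,

$$|(\hat Q-P)g_\beta|\le\operatorname{dist}(\hat Q)+\operatorname{dist}(P)\le2\operatorname{dist}(P)+1/n.$$

It remains to show that $\operatorname{dist}(P)=O_{\mathbb P}(\mathscr R_n)$.

Condition on $\bar\beta$ and let $\mathcal S=\{b\in\mathcal B:|b-\bar\beta|\le\rho\}$. For $b\in\mathcal S$ we have $|g_b|\le M$ and $\|g_b\|_2\le CT^{-s_2}$.

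Suppose $b,\tilde b\in\mathcal S$ satisfy $|b-\tilde b|\le1/(T\log^2n)$, and put $h=1/(T\log n)$. Outside an event of probability at most $2e^{-c\log^2n}$, we have $|z'(b-\tilde b)|\le h$, and hence

$$|g_b-g_{\tilde b}|\le\int_{-h}^h|\partial m^{\rm hi}(w,z'b+u)|\,du.$$

On the exceptional event the difference is at most $2M$. Lemma 1(c) therefore gives

$$\|g_b-g_{\tilde b}\|_2\le CT^{-s_2}/\log n.\tag{6}$$

For arbitrary $b,\tilde b\in\mathcal S$, Lemma 1(b) gives

$$|g_b-g_{\tilde b}|\le CA(w)(1+|z|)^{q+1}|b-\tilde b|.\tag{7}$$

Take nets $\mathcal N_1,\mathcal N_2\subset\mathcal S$ with meshes $1/(T\log^2n)$ and $n^{-(s+q+2)}$. Since $T\rho\le C\log^{3/2}n$, they can be chosen so that

$$\log|\mathcal N_1|\le Ck\log\log n,\qquad \log|\mathcal N_2|\le Ck\log n.$$

For a finite class $\mathcal F$ of functions bounded by $2M$ with $L^2$ norms at most $\bar\sigma$, Bernstein's maximal inequality states that

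$$\mathbb E\max_{g\in\mathcal F}|(\mathbb P_1-P)g|\le C\bar\sigma\sqrt{\frac{\log(2|\mathcal F|)}N}+CM\frac{\log(2|\mathcal F|)}N .$$

Apply it first to $\{g_b:b\in\mathcal N_1\}$. Then apply it, using (6), to the increments from each point of $\mathcal N_2$ to its nearest point in $\mathcal N_1$. Use (7) to pass from $\mathcal N_2$ to $\mathcal S$. We obtain

$$\mathbb E[\operatorname{dist}(P)\mid\bar\beta]\le CT^{-s_2}\sqrt{\frac{k\log\log n}n}+CM\frac{k\log n}n+Cn^{-s-3/2}.$$

The ratio of the second term to the first is at most $C(k/n)^{1/4}n^{\delta/8}\log^2n$, which tends to zero. The third term is also negligible, because $T^2\le n$. ∎

### A.4 Proof of Theorem 1

Let $\hat\Sigma_l$ be the second-moment matrix of block $l$. With probability tending to one,

$$|\bar\beta-\beta|\le\rho,\qquad \max_l\|\hat\Sigma_l-\Sigma\|_{\rm op}\le C\sqrt{kB/n}=o(1).$$

The first bound holds because $|\bar\beta-\beta|^2=O_{\mathbb P}(k\log n/n)$. The second follows from a union bound. We work on this event.

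Condition on the pilot sample, the first subsample, and the covariates of the second subsample. Then $\hat Q$ is fixed. The $\hat\beta_l$ are independent, with mean $\beta$ and covariance at most $(C_1B/n)I$. Thus Lemma 2 applies to $\hat\tau_1=F^\sharp(\hat\beta_1,\dots,\hat\beta_B)$, where

$$F=F_{\mathbb P_1,T}+F_{\hat Q,U}-F_{\hat Q,T}.$$

*Terms of order two and higher.* By Lemma 3(b), the terms involving $\hat Q$ contribute $o(1/n)$ to the conditional second moment of the remainder. For the empirical term,

$$\mathbb E\Big[\big|\mathbb P_1[g_{T,j}z^{\otimes j}]\big|^2\,\Big|\,\bar\beta\Big]\le\big|P[g_{T,j}z^{\otimes j}]\big|^2+\frac1NP[g_{T,j}^2|z|^{2j}].$$

Lemma 3(b) handles the first summand. By Lemmas 1(b) and 3(a), the second is at most $N^{-1}C^jT^{2j-2}k^j$. Its total contribution is bounded by

$$\frac1{NT^2}\sum_{j\ge2}\frac{(C_2T^2k/n)^j}{j!}\le\frac{n^{C_2c_T}}{NT^2},$$

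where $C_2$ does not depend on $c_T$. If $c_T\le\delta/(2C_2)$, this is $o(1/n)$ by (2). Hence $\mathrm{Rem}=o_{\mathbb P}(n^{-1/2})$.

*The linear term.* For every $Q\in\mathcal Q$ we have $|Q[gz]|\le C\|g\|_{Q,2}$. Lemmas 1(c) and 3(a) therefore give

$$|\hat Q[(g_{U,1}-g_{T,1})z]|=o(1),\qquad |P[g_{T,1}z]-\Gamma|=o(1).$$

Also $|(\mathbb P_1-P)[g_{T,1}z]|=O_{\mathbb P}(\sqrt{k/n})$. It follows that $|\nabla F(\beta)-\Gamma|=o_{\mathbb P}(1)$.

The average of the block estimates has conditional covariance at most $(C_1/n)I$. The linear term is therefore

$$\frac1N\sum_{l=1}^B\sum_{i\in\text{block }l}\Gamma'\hat\Sigma_l^{-1}z_i\varepsilon_i+o_{\mathbb P}(n^{-1/2}).$$

Replacing each $\hat\Sigma_l$ by $\Sigma$ changes this sum by a conditionally centered variable with variance $o(1/n)$. So the linear term equals $\mathbb P_2[\Gamma'\Sigma^{-1}z\varepsilon]+o_{\mathbb P}(n^{-1/2})$.

*The constant term.* By Lemma 3(a),

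$$F(\beta)=\mathbb P_1m_T(w,\mu)+\hat Qm^{\rm hi}(w,z'\beta)+O_{\mathbb P}(1/n).$$

Lemma 1(a) with $p=2$ gives $(\mathbb P_1-P)(m_T-m)(w,\mu)=o_{\mathbb P}(n^{-1/2})$. Combining this with Lemma 4,

$$F(\beta)=Pm_U(w,\mu)+(\mathbb P_1-P)m(w,\mu)+O_{\mathbb P}(\mathscr R_n)+o_{\mathbb P}(n^{-1/2}).$$

Lemma 1(a) with $p=1$ gives $|Pm_U(w,\mu)-\tau|\le CU^{-s_1}$, which is controlled by (3).

Now average over the two assignments of the subsamples. The pilot contains only $o(n)$ observations, so the average of $\psi$ over the other $2N$ observations differs from its full-sample average by $o_{\mathbb P}(n^{-1/2})$. This proves the expansion of $\hat\tau$.

For $\tilde\tau$, omit the terms involving $\hat Q$. The bias is then $Pm_T(w,\mu)-\tau=O(T^{-s_1})=O(\mathscr C_n)$.

*Studentization.* Lemma 1(b) and (c) give

$$\|\partial m_{\log n}(w,z'\bar\beta)-\dot m\|_2\le C\rho\log n+C(\log n)^{-1/2}.$$

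The sampling error of $\hat\Gamma$ is $O_{\mathbb P}(\sqrt{k/n})$. Hence $|\hat\Sigma^{-1}\hat\Gamma-\Sigma^{-1}\Gamma|=o_{\mathbb P}(1)$. Moreover, $\|m(w,z'\bar\beta)-m(w,\mu)\|_4\le C\rho$.

The function defining $\hat V$ is thus within $o_{\mathbb P}(1)$ of $\psi+\tau$ in $L^2(P)$, and its $L^4(P)$ norm is $O_{\mathbb P}(1)$. It does not depend on the second subsample, so Chebyshev's inequality gives $\hat V-V=o_{\mathbb P}(1)$. Finally, $\|\psi\|_4\le C$, so Lyapunov's theorem gives the normal limit. ∎

### A.5 Proof of Theorem 2

The functions $m(w,z'\bar\beta,\theta)$ are Lipschitz in the fixed-dimensional parameter $\theta$, with a square-integrable envelope. Their means are within $C\rho$ of $G(\theta)$ when $|\bar\beta-\beta|\le\rho$. Hence

$$\sup_\theta|\mathbb P_1m(w,z'\bar\beta,\theta)-G(\theta)|=O_{\mathbb P}(\rho).$$

Assumption 3 then gives $\theta^{(0)}-\theta_0=O_{\mathbb P}(\rho)$ and $\hat M-M_0=O_{\mathbb P}(\rho)$. The singular values of $M_0$ are at least $1/C_0$, so $\hat HM_0=I+O_{\mathbb P}(\rho)$. Assumption 3(iii) also implies $\|\psi_\theta-\psi_{\theta_0}\|_2\le C|\theta-\theta_0|$.

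We use Le Cam's discretization argument. Suppose $\theta^{(j)}-\theta_0=O_{\mathbb P}(e_j)$. With arbitrarily high probability, $\bar\theta^{(j)}$ belongs to a deterministic set of boundedly many grid points within $O(e_j)$ of $\theta_0$. Theorem 1 applies at each of these points, so

$$\hat\tau(\bar\theta^{(j)})=M_0(\bar\theta^{(j)}-\theta_0)+\frac1n\sum_i\psi_{\theta_0}(w_i)+O_{\mathbb P}(e_j^2)+o_{\mathbb P}(n^{-1/2}).$$

Consequently,

$$\theta^{(j+1)}-\theta_0=-\hat H\frac1n\sum_i\psi_{\theta_0}(w_i)+O_{\mathbb P}(\rho e_j)+o_{\mathbb P}(n^{-1/2})=O_{\mathbb P}(e_{j+1}).$$

For large $n$ we have $\rho\le n^{-\delta/4}$, so $e_{J-1}=n^{-1/2}$. Taking $j=J-1$ gives the representation. The same discretization proves consistency of the variance estimator. The proof for $\tilde\tau$ is identical. ∎

## Appendix B: Proofs for Sections 4–6

### B.1 A Common Construction

Put $d=k-1$ and $\sigma^2=1/(9n)$. Write $z=(z_1,x')'$ and $\beta=(1,\xi')'$, and give $\xi$ the prior $\mathrm N(0,\sigma^2I_d)$. Chernoff's bound yields

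$$\mathbb P[|\xi|>1]\le2^{d/2}e^{-9n/4}\le e^{-n}.\tag{8}$$

For a function $g:\mathbb R\to[-1,1]$, generate $z$ and $r$ as in $\mathcal G$, and generate $y\in\{-1,1\}$ with

$$\mathbb E[y\mid z,r]=g(z'\beta).$$

This law belongs to $\mathcal G$ when $|\xi|\le1$. Let $\mathsf M_g$ be the law of the sample after averaging over the prior. If $g=0$, then $\tau=0$ for every $\xi$.

Let $\zeta=\xi+\sigma e$, where $e\sim\mathrm N(0,I_d)$ is independent of everything else. Then

$$\zeta\sim\mathrm N(0,2\sigma^2I_d),\qquad \xi\mid\zeta\sim\mathrm N(\zeta/2,\sigma^2I_d/2).\tag{9}$$

The next lemma shows that the first-step responses can be simulated from $\zeta$.

**Lemma 5.** There is a randomized polynomial-time map, not depending on $g$, that turns $(\zeta,(z_i,y_i)_{i\le n})$ into a sample whose law is within $e^{-n/2}$ of $\mathsf M_g$ in total variation.

*Proof.* Let $X$ be the matrix with rows $x_i'$. With probability at least $1-e^{-n/2}$ we have $\|X\|_{\rm op}\le3\sqrt n$, and hence $\sigma^2XX'\preceq I$. On this event define the response vector by

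$$(r_i)_i=(z_{i1})_i+X\zeta+(I-\sigma^2XX')^{1/2}\tilde e,\qquad \tilde e\sim\mathrm N(0,I_n).$$

Given $\xi$ and all $(z_i,y_i)$, this vector is Gaussian with mean $(z_i'\beta)_i$ and identity covariance. ∎

Set $\vartheta=0$ if $\gamma=0$, and $\vartheta=(s+1)\pi/2$ if $\gamma=1$.

**Lemma 6.** Let $\mu\sim\mathrm N(0,v)$ with $1\le v\le2$. For all large $\omega$, restricted to powers of two when $\gamma=0$,

$$\mathbb E[f(\mu)\cos(\omega\mu-\vartheta)]\ge c\,\omega^{-s-\gamma}.$$

*Proof.* For $\gamma=0$, the expectation equals

$$\tfrac12\sum_j2^{-js}\big(e^{-v(\omega-2^j)^2/2}+e^{-v(\omega+2^j)^2/2}\big)\ge\tfrac12\omega^{-s}.$$

For $\gamma=1$, let $\varphi_v$ be the density of $\mu$. Integrating by parts $s+2$ times gives, uniformly in $v$,

$$\int_0^\infty u^s\varphi_v(u)e^{i\omega u}\,du=s!\,\varphi_v(0)(i/\omega)^{s+1}+O(\omega^{-s-2}).$$

Multiply by $e^{-i\vartheta}$ and take real parts. ∎

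### B.2 Proof of Theorem 3

We use the second-moment method for mixtures (Ingster and Suslina, 2003). Choose a power of two $t$ such that

$$32\log n\le t^2\sigma^2d<128\log n .$$

Thus $t\asymp\sqrt{n\log n/k}$. Let $\omega$ equal one if $\gamma=0$, and let it be uniform on $[1,2]$ if $\gamma=1$. For a small constant $c_1$, set

$$g_0(u)=\mathbb E_\omega\cos(\omega tu-\vartheta),\qquad a^2=c_1t^\gamma\frac{k\log\log n}n,\qquad g=ag_0 .$$

Then $a\to0$. By Lemma 6, whenever $|\xi|\le1$,

$$\tau\ge ca\,t^{-s-\gamma}\ge2c_2\mathscr R_n\tag{10}$$

for some $c_2>0$.

We show that the total variation distance between $\mathsf M_g$ and $\mathsf M_0$ tends to zero. By Lemma 5, it suffices to compare the two laws of $(\zeta,(z_i,y_i)_i)$. Their likelihood ratio $\Lambda$ is the average of $\prod_i(1+ay_ig_0(z_i'\beta))$ over the law of $\xi$ given $\zeta$.

Let $\xi$ and $\tilde\xi$ be conditionally independent draws from that law, and put $\tilde\beta=(1,\tilde\xi')'$. The covariates are independent of $(\zeta,\xi,\tilde\xi)$, so

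$$\mathbb E_0[\Lambda^2]=\mathbb E\big[(1+a^2S)^n\big],\qquad S=\mathbb E_z[g_0(z'\beta)g_0(z'\tilde\beta)].$$

For $\omega,\tilde\omega\in[1,2]$, write

$$E=|\omega\beta-\tilde\omega\tilde\beta|^2=(\omega-\tilde\omega)^2+|\omega\xi-\tilde\omega\tilde\xi|^2 .$$

If $|\tilde\xi|\le1$, then

$$|\xi-\tilde\xi|\le|\omega\xi-\tilde\omega\tilde\xi|+|\omega-\tilde\omega|\le\sqrt{2E}.$$

Hence $E\ge(\omega-\tilde\omega)^2/2+|\xi-\tilde\xi|^2/4$. Also $|\omega\beta+\tilde\omega\tilde\beta|\ge2$. The product formula for cosines and the Gaussian characteristic function now give, for independent copies $\omega,\tilde\omega$,

$$|S|\le\mathbb E\big[e^{-t^2(\omega-\tilde\omega)^2/4}\big]e^{-t^2|\xi-\tilde\xi|^2/8}+e^{-2t^2}\le Ct^{-\gamma}e^{-t^2|\xi-\tilde\xi|^2/8}+e^{-2t^2}.$$

By (8), the event $|\tilde\xi|>1$ contributes at most $2^ne^{-n}$ to $\mathbb E_0[\Lambda^2]$. By (9), $|\xi-\tilde\xi|^2=\sigma^2d\,\Xi$, where $\Xi\sim\chi_d^2/d$. Choose $c_1$ so that $Cc_1\le1/8$. Since $ne^{-2t^2}\to0$,

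$$\mathbb E_0[\Lambda^2]\le o(1)+(1+o(1))\,\mathbb E\exp\Big(\frac k8(\log\log n)\,n^{-4\Xi}\Big).$$

We split the last expectation into three regions, using $\mathbb P[\Xi\le u]\le(ue^{1-u})^{d/2}$ for $u<1$.

- On $\{\Xi\ge1/2\}$, the exponent tends to zero uniformly. The contribution is at most $1+o(1)$.
- On $\{(\log n)^{-1/2}\le \Xi<1/2\}$, the exponent is $o(k)$ and the probability is at most $e^{-ck}$. The contribution tends to zero.
- On $\{\Xi<(\log n)^{-1/2}\}$, the contribution is at most $\exp\{(k/8-d/4)\log\log n+d/2\}$, which tends to zero.

Thus $\mathbb E_0[\Lambda^2]\to1$, and the total variation distance tends to zero.

Given an estimator, consider the test that rejects $\mathsf M_0$ when $\check\tau\ge c_2\mathscr R_n$. Its two error probabilities sum to at least $1-o(1)$. By (8) and (10),

$$\sup_{P\in\mathcal G}\mathbb P[|\check\tau-\tau|\ge c_2\mathscr R_n]\ge1/2-o(1).$$

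For the term $n^{-1/2}$, fix $\xi=0$ and compare $g=0$ with $g=\operatorname{sign}(f)/(4\sqrt n)$. The values of $\tau$ differ by a positive multiple of $n^{-1/2}$. The chi-square divergence is at most $e^{1/16}-1$, so the total variation distance is below $1/3$. The same testing argument gives an error probability of at least $1/3$. For each $n$, use whichever of the two separations is larger. ∎

### B.3 Proof of Theorem 4

Suppose we are given $n$ CLWE samples in dimension $\ell\le d$. We convert them into a sample whose law is close to $\mathsf M_0$ in the null case and close to $\mathsf M_g$ in the planted case, where

$$g(u)=e^{-1/2}\cos(tu-\vartheta).$$

Here $t$ is a power of two with $C_3\sqrt{\ell n/k}\le t<2C_3\sqrt{\ell n/k}$, and $C_3$ is a large constant. Put $\nu=6\sqrt\ell/t$. Then $\nu/(\sigma\sqrt d)\le26/C_3$. We choose $C_3$ so that this ratio is at most $1/200$.

*Step 1: raising the dimension.* Append $d-\ell$ independent standard Gaussian coordinates to each $x_i^\circ$. Apply a common Haar-distributed orthogonal matrix, and call the results $x_i$. Draw independent $z_{i1}\sim\mathrm N(0,1)$ and set $z_i=(z_{i1},x_i')'$. In the planted case,

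$$\phi_i=t\nu\,v'x_i+e_i\pmod{2\pi},$$

where $v$ is uniform on the unit sphere of $\mathbb R^d$. Given $v$, the $z_i$ are i.i.d. standard Gaussian, so they are independent of $v$.

*Step 2: embedding the hidden direction.* Independently draw

$$\zeta\sim\mathrm N(0,2\sigma^2I_d),\qquad \xi_1\sim\mathrm N\big(0,(\sigma^2/2-\nu^2/d)I_d\big).$$

For the analysis of the planted case, define

$$\xi=\zeta/2+\xi_1+\nu v,\qquad \beta=(1,\xi')'.$$

The algorithm knows $\zeta$ and $\xi_1$, but it does not know $\xi$.

If $\nu v$ were replaced by $\nu\sqrt \Xi\,v$, with an independent $\Xi\sim\chi^2_d/d$, then $(\zeta,\xi)$ would have exactly the law (9). Given $(\zeta,v,\Xi)$, this replacement shifts a spherical Gaussian vector by $\nu|\sqrt \Xi-1|$. The coordinates of that vector have standard deviation at least $\sigma/2$. The total variation distance from (9) is therefore at most

$$\frac\nu\sigma\,\mathbb E|\sqrt \Xi-1|\le\frac\nu\sigma\sqrt{\frac2d}\le\frac1{100}.$$

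*Step 3: generating the outcomes.* Draw independent signs $y_i$ with conditional means

$$\cos\big(\phi_i+tz_{i1}+tx_i'(\zeta/2+\xi_1)-\vartheta\big).$$

In the null case, these are fair signs, independent of one another, of the covariates and of $\zeta$. In the planted case, the argument of the cosine is $tz_i'\beta-\vartheta+e_i$ modulo $2\pi$. Averaging over the $e_i$ shows that, given the covariates and $(\zeta,\xi_1,v)$, the $y_i$ are independent with means $g(z_i'\beta)$.

*Step 4: generating the first step.* Apply the map of Lemma 5. In the null case, the law of the output is within $o(1)$ of $\mathsf M_0$ in total variation. In the planted case, it is within $1/100+o(1)$ of $\mathsf M_g$. All four steps take time polynomial in $n$.

*Conclusion.* By Lemma 6, there is $c_3>0$ such that, under $g$ and for $|\xi|\le1$,

$$\tau\ge2b_{n,\ell},\qquad b_{n,\ell}=c_3\Big(\frac k{n\ell}\Big)^{(s+\gamma)/2}.$$

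Suppose $|\check\tau-\tau|<b_{n,\ell}$ with probability at least $2/3$ throughout $\mathcal G$. Accept when $\check\tau\ge b_{n,\ell}$. The acceptance probability is at most $1/3+o(1)$ in the null case and at least $2/3-1/100-o(1)$ in the planted case. The difference eventually exceeds $1/4$.

If the first claim of the theorem fails, then for all large $n$ the estimator has error below $n^{-\epsilon}\mathscr C_n$ with probability at least $2/3$ throughout $\mathcal G$. Given $\ell$, take $n=\ell^{J_0}$ for a large fixed integer $J_0$. For large $\ell$ we have $\ell\le d$ and $n^{-\epsilon}\mathscr C_n\le b_{n,\ell}$. The test then solves CLWE in polynomial time, contradicting Assumption 4(i).

For the second claim, let $n^{J_1}$ bound the running time of the test, and take $n=\lfloor2^{c_0\ell/J_1}\rfloor$. Then $\ell\asymp\log n$, so $\ell\le d$ and $b_{n,\ell}\ge c_4\mathscr C_n$ for some $c_4>0$. An estimator with error below $c_4\mathscr C_n$ with probability at least $2/3$ throughout $\mathcal G$, for all large $n$, would contradict Assumption 4(ii). ∎

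### B.4 Proof of Corollary 1

The upper bounds follow from Theorem 1. Indeed, $\mathscr R_n=o(n^{-1/2})$ for $\alpha\le3/5$, and $\mathscr C_n=o(n^{-1/2})$ for $\alpha\le1/2$.

For the lower bounds, use the constructions of Sections B.2 and B.3 with $f(u)=u_+$, the same $k$, and $3n$ observations. In both constructions $|g|\le2/3$ and $|\mathbb E g(\mu)|\le e^{-t^2/2}$. With probability tending to one, at least $n$ observations have $y_i=1$. Retain the first $n$ of them.

Given $\xi$, the retained observations are i.i.d. They have the same Gaussian regression of $r$ on $z$. Their covariates have density

$$\frac{1+g(z'\beta)}{1+\mathbb Eg(\mu)}\in[1/4,2]$$

relative to the standard Gaussian law. Their law therefore belongs to $\mathcal P$ when $|\xi|\le1$.

Under this law, the mean of $\mu_+$ equals

$$\frac{|\beta|/\sqrt{2\pi}+\mathbb E[y\mu_+]}{1+\mathbb Eg(\mu)},$$

where the expectations refer to the original law. Under the prior, $|\beta|^2=1+\sigma^2d+O_{\mathbb P}(\sqrt k/n)$, and $\sqrt k/n=o(n^{-1/2})$.

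Apply a uniformly root-$n$ consistent estimator to the retained sample, and subtract the known constant $\sqrt{(1+\sigma^2d)/(2\pi)}$. The result estimates $\mathbb E[y\mu_+]$ with error $O_{\mathbb P}(n^{-1/2})$ under both mixtures. For $\alpha>3/5$, it would separate the indistinguishable mixtures of Section B.2. For $\alpha>1/2$, a polynomial-time version would solve CLWE by Section B.3.

These instances also arise from randomized experiments. Draw an independent fair treatment indicator $W$ and set $Y=(2W-1)r/2$. ∎
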